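\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\PHP}{\mathrm{PHP}}
\newcommand{\Ts}{\mathrm{T}}
\newcommand{\Sreg}{S^{\mathrm{reg}}}
\newcommand{\E}{\mathbb E}

\title{Irregularity and Proof Size\\ in Pigeonhole and Tseitin Refutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The standard resolution refutation of the pigeonhole principle is a
dynamic program over subsets and has size $2^n n^{O(1)}$. It is
regular, meaning that no variable is resolved twice on a path, and so
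is the standard refutation of a Tseitin formula. We show that for both
kinds of formula, regularity costs an exponential factor.

For $n+1$ pigeons and $n$ holes we construct a resolution refutation
of size $O(1.99999^n)$. We also prove that every regular refutation
has size $\Omega(2^n/n^{3/2})$, even with the functionality and onto
axioms. For the Tseitin formula of a sufficiently good spectral
expander with $M$ edges, regular resolution needs size about
$2^{M/2}$, while general resolution needs at most about $2^{0.48M}$.
This disproves Urquhart's conjecture that Tseitin formulas have regular
shortest refutations, already for graphs of bounded degree. Both
refutations come from one device, which stores a pair of binary choices
in three states instead of four and restarts the argument when an
unverified presumption fails.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\clearpage

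\section{Introduction}
\label{sec:intro}

Placing $n+1$ pigeons in $n$ holes fails for a reason that resolution
cannot express, since a clause cannot count. The standard refutation
enumerates instead. It treats the pigeons one at a time and has a
clause for every set of holes that may remain, or it does the same with
the two roles exchanged. A refutation of this kind goes back to Cook
\cite{Cook76} and has size $2^n n^{O(1)}$. The parity formulas of
Tseitin \cite{Tseitin68} are refuted in a similar way, by treating the
vertices of a graph one at a time and enumerating the values on the
current cut. In both proofs almost all clauses occur near the halfway
point.

These two families are the classical hard examples for resolution.
Haken \cite{Haken85} proved a lower bound $2^{\Omega(n)}$ for the
first, and Urquhart \cite{Urquhart87} proved an exponential lower bound
for the second on expanders. Both arguments were later simplified
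\cite{BeamePitassi96,BenSassonWigderson01}. They show that enumeration
is optimal up to a constant factor in the exponent, and they leave the
constant open. Shorter refutations are known when there are far more
pigeons than holes \cite{BussPitassi97,Raz02}. For $n+1$ pigeons, to
our knowledge, the base $2$ has never been improved.

The standard refutations are \emph{regular}: no path resolves a variable
twice. Huang and Yu \cite{HuangYu87} found the first formula with no
regular shortest refutation, and superpolynomial and exponential
separations followed
\cite{Goerdt93,AJPU07,Urquhart11,VinyalsEtAl20}. All these formulas
were designed for that purpose. For Tseitin formulas, the conjecture
that a shortest refutation can be taken regular goes back to Urquhart
\cite{Urquhart87}. On graphs of bounded degree their regular size is
now known up to a constant factor in the exponent
\cite{ItsyksonEtAl21,deColnetMengel23}, which is too coarse to decide
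the conjecture. We settle it, together with its pigeonhole counterpart:
\begin{quote}
\emph{Can resolving a variable more than once on a path shorten the
refutations of the pigeonhole and Tseitin formulas?}
\end{quote}

We work with ordinary dag-like resolution and the usual encodings,
without extension variables or symmetry rules
(Section~\ref{sec:model}). The size of a refutation is its number of
clauses.

\paragraph{Results.}
The answer is yes for both families (Table~\ref{tab:results}). Each
case needs two bounds: a regular lower bound with the right constant in
the exponent, and an irregular refutation below it.

\emph{Tseitin formulas.} Let $G$ be a $d$-regular graph whose
nontrivial eigenvalues have absolute value at most $d/1000$. If $G$ is
large, the least size of a refutation of its Tseitin formula is at most
the $0.97$th power of the least size of a regular one
(Theorem~\ref{thm:tseitin}). This covers complete graphs, as well as
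random regular graphs and nonbipartite Ramanujan graphs of large
constant degree.

\emph{The pigeonhole principle.} General resolution refutes it in size
$O(1.99999^n)$ (Theorem~\ref{thm:upper}). Regular resolution needs size
$\Omega(2^n/n^{3/2})$ (Theorem~\ref{thm:lower}), so the standard
refutation is optimal among regular ones up to a polynomial factor. We
have not optimized the constants in the upper bounds. On the pigeonhole
formulas and on expanders of bounded degree, the gap between the two
systems cannot exceed a fixed power, by the lower bounds cited above.

\begin{table}[t]
\caption{Least refutation size. In the second row the graph is an
$\eta$-expander with $M$ edges, and $o(1)$ tends to zero as its number
of vertices grows.}
\label{tab:results}
\smallskip
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{@{}llll@{}}
\toprule
Formula & Regular, lower bound & General, upper bound & Theorem\\
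\midrule
Pigeonhole, $n$ holes & $\Omega(2^n/n^{3/2})$ & $O(1.99999^n)$
 & \ref{thm:upper}, \ref{thm:lower}\\
Tseitin & $2^{(0.5-2.5\eta)M}$ & $2^{(0.48+\eta+o(1))M}$
 & \ref{thm:tseitin}\\
\bottomrule
\end{tabular}
\end{table}

\paragraph{Techniques.}
At the halfway point a refutation stores many bits but uses only their
sum. We group the bits in pairs. A pair is stored only when it is known
to be $00$ or $11$; otherwise its sum is \emph{presumed} to be one.
This is a decision list \cite{Rivest87} with three rules, and it costs
$\sqrt3$ per bit instead of $2$. The refutation passes the halfway
point on presumed values and verifies them afterwards, where
enumeration is cheaper. A failed presumption restarts the argument, and
a fixed order of priority among the pairs ensures termination
(Lemma~\ref{lem:restart}), as in a finite injury argument
\cite{Friedberg57}. The restarts are the source of irregularity. The
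pigeonhole refutation also uses the greedy rule for balancing vectors
\cite{Spencer77}. The regular lower bounds are bottleneck counts in the
style of Haken; for the pigeonhole principle the sharp base comes from
an involution on the critical assignments.

\section{Model and preliminaries}
\label{sec:model}

All logarithms are to base two, and $h_2$ denotes binary entropy. We
use the standard estimate that, for $0<p\le1/2$ and $r\ge0$, a set of
size $\ell$ has at most
\begin{equation}
 2^{h_2(p)\ell}\Bigl(\frac{1-p}{p}\Bigr)^{r}
 \label{eq:subsets}
\end{equation}
subsets of size at most $p\ell+r$. Indeed, when elements are chosen
independently with probability $p$, each such subset has probability at
least the reciprocal of~\eqref{eq:subsets}.

\paragraph{Refutations and formulas.}
A \emph{refutation} of a CNF formula $F$ is a rooted directed acyclic
graph whose nodes carry clauses. The leaves carry clauses of $F$, called
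\emph{axioms}; every other node carries the resolvent of its two
children; and the root carries the empty clause. It is \emph{regular}
if no variable is resolved at two nodes of one path. We write $S(F)$
and $\Sreg(F)$ for the least number of nodes in a refutation and in a
regular refutation.

The formula $\PHP_n$ has variables $x_{ij}$ for pigeons $i\in[n+1]$ and
holes $j\in[n]$. It consists of the pigeon axioms $\bigvee_jx_{ij}$ and
the hole axioms $\neg x_{ij}\vee\neg x_{i'j}$ for $i\ne i'$. The
formula $\PHP_n^+$ also has the functionality axioms
$\neg x_{ij}\vee\neg x_{ij'}$ for $j\ne j'$ and the onto axioms
$\bigvee_ix_{ij}$.

Let $G=(V,E)$ be a connected graph, and let $\chi:V\to\mathbb F_2$ be a
\emph{charge} with $\sum_v\chi(v)=1$. The Tseitin formula $\Ts(G,\chi)$
has a variable $x_e$ for each edge. For each vertex $v$ it has the
$2^{\deg v-1}$ clauses of width $\deg v$ that express
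$\sum_{e\ni v}x_e=\chi(v)$ in $\mathbb F_2$.

\paragraph{Records and restarts.}
We describe refutations by Pudl\'ak's game \cite{Pudlak00}. A
\emph{record} is a partial assignment, and play starts from the empty
record. In one move the Prover either deletes some entries or queries a
variable. If the variable is unassigned, the Adversary chooses its
value, regardless of any deleted answers, and the value joins the
record. If it is assigned, the Prover just reads its value. The Prover
wins when the record falsifies an axiom. A strategy may depend on the
whole history of play; only the records are counted.

\begin{lemma}[Counting records \cite{Pudlak00}]
\label{lem:game}
If the Prover has a strategy that wins every play in finitely many
moves and uses only records from a family $\mathcal R$, then
$S(F)\le|\mathcal R|$.
\end{lemma}

A \emph{state} is a word $s\in\{*,0,1\}^m$. The symbol $*$ marks a pair
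about which we have only a presumption. A \emph{successor} of $s$ is a
state
\begin{equation}
 (s_1,\ldots,s_{k-1},b,*,\ldots,*),
 \qquad\text{where $s_k=*$ and $b\in\{0,1\}$.}
 \label{eq:successor}
\end{equation}

\begin{lemma}[Restarting]
\label{lem:restart}
Assign a record $\rho(s)\in\mathcal R$ to each state, with
$\rho(*,\ldots,*)$ empty. Suppose that from every $\rho(s)$ the Prover
can play a finite \emph{round}, using only records in $\mathcal R$,
that ends in a win or in a record containing $\rho(s')$ for a successor
$s'$ of $s$. Then $S(F)\le|\mathcal R|$.
\end{lemma}

A successor that changes position $k$ retains nothing about later
positions. A round may therefore verify the pairs in the order
$m,m-1,\ldots,1$ and discard the stored information about each pair as
it goes. It never has to hold the whole state and all verified values
at once.

\paragraph{Paths in a regular refutation.}
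A regular refutation is a read-once branching program \cite{LNNW95}. A
node that resolves $x$ queries $x$, and the answer leads to the child
whose literal on $x$ it falsifies. The answers along a path from the
root to a node $v$ form a partial assignment, the \emph{history} of the
path, which falsifies the clause $C_v$ at $v$. Every total assignment
thus follows a path to an axiom that it falsifies. Our lower bounds use
regularity through the following standard fact.

\begin{lemma}[Persistence]
\label{lem:persist}
In a regular refutation, let a path with history $\tau$ end at $v$, and
let a total assignment extending $\tau$ lead to the axiom $A$. Every
literal of $A$ whose variable is assigned by $\tau$ belongs to $C_v$.
\end{lemma}

The three lemmas are proved in Appendix~\ref{app:game}.

\section{Tseitin formulas}
\label{sec:tseitin}

We begin with the family on which the device is simplest. For
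$\eta<1$, an \emph{$\eta$-expander} is a simple $d$-regular graph,
$d\ge1$, all of whose adjacency eigenvalues except the largest have
absolute value at most $\eta d$.

\begin{theorem}[Tseitin formulas]
\label{thm:tseitin}
Let $G$ be an $\eta$-expander of degree $d$ with $n$ vertices and $M$
edges, and let $F=\Ts(G,\chi)$. Then
\[
 \log\Sreg(F)\ge(0.5-2.5\eta)M,\qquad
 \log S(F)\le(0.48+\eta)M+O(d+\log n).
\]
In particular, $S(F)\le\Sreg(F)^{0.97}$ whenever $\eta\le10^{-3}$ and
$n$ exceeds an absolute constant.
\end{theorem}

Infinite families of $10^{-3}$-expanders of constant degree exist, both
explicit and random \cite{LPS88,Friedman08}. For their large members no
shortest refutation is regular, so Urquhart's conjecture is false. It
remains false if a factor polynomial in the size of the formula is
allowed.

For the lower bound, an Adversary answers at random while keeping one
large component of odd charge. When that component first shrinks to at
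most half of the vertices, persistence shows that the current clause
mentions about $M/2$ edges. Fewer than $n$ answers were forced, so each
such clause is reached with probability about $2^{-M/2}$ at most.

\paragraph{Upper bound: presuming the middle cut.}
Split the vertices into halves $A$ and $B$, and split each half into
parts of about $0.4n$ and $0.1n$ vertices. Pair up the roughly $M/2$
edges between $A$ and $B$. The states number about
$3^{M/4}<2^{0.4M}$, and the presumed sums point to a half with
inconsistent parity. Querying the $0.08M$ edges between its two parts
points to one part $U$. The Prover then verifies the pairs on the
boundary of $U$ and discards the others. If no presumption fails, the
standard refutation finishes inside $U$, where every cut has at most
about $2(0.4)(0.6)M=0.48M$ edges. Appendix~\ref{app:tseitin} gives both
proofs.

\section{The pigeonhole principle in general resolution}
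\label{sec:upper}

For the pigeonhole principle, the bit attached to a hole says which
half of the pigeons uses it.

\begin{theorem}[A base below two]
\label{thm:upper}
Put $\kappa=\frac12-\frac1{512}$. Then
\[
 S(\PHP_n)\le2^{h_2(\kappa)n+O(n^{3/4})}=O(1.99999^n).
\]
\end{theorem}

Divide the pigeons into two sides and the holes into pairs. A pair is
either known to be closed to one side, or presumed to supply at most
one hole to each side. There are $3^{n/2}$ states, and in each of them
some side has fewer presumed holes than pigeons. Verifying this at once
would lead to about $\binom n{n/2}$ records. So the Prover first
removes about $n/512$ pigeons of that side together with their holes.
After verification it then holds a set of about $\kappa n$ holes at
most, and the standard refutation costs $2^{h_2(\kappa)n+o(n)}$ from
there.

\paragraph{Spreading the removed holes.}
One difficulty has no analogue for Tseitin formulas. The Adversary
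chooses which holes are removed, and a pair that also records removals
has seven configurations rather than three. If the removals were
concentrated in the pairs verified last, the saving would be lost. The
Prover therefore tries out about $n/32$ pigeons, in groups of size about
$n^{1/4}$, and removes only a sixteenth of the groups. A balancing rule
chooses them so that the removed holes are sparse in every initial
segment of the pairs. Since whole groups are chosen, the set of
remaining pigeons has only $2^{o(n)}$ possible values.
Appendix~\ref{app:upper} contains the strategy and the count.

\section{The pigeonhole principle in regular resolution}
\label{sec:lower}

No regular refutation achieves an exponential saving, even with the
additional axioms.

\begin{theorem}[The regular base is two]
\label{thm:lower}
For $n\ge1$ and $N=n+1$,
\[
 \Sreg(\PHP_n^+)\ge\frac1{N+6}\binom N{\lfloor N/2\rfloor+1}
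 =\Omega\bigl(2^n/n^{3/2}\bigr).
\]
\end{theorem}

Adding axioms cannot increase either size measure, so the two theorems
apply to all the usual versions of the principle.

\begin{corollary}
If $\PHP_n\subseteq F\subseteq\PHP_n^+$, then
$\Sreg(F)/S(F)\ge2^{\Omega(n)}$.
\end{corollary}

To prove Theorem~\ref{thm:lower}, we follow a random matching of $n$
pigeons onto the holes through the refutation. At each node we consider
the pigeons that could still be the unmatched one. By persistence, the
node determines this set and the holes that it occupies. The step at
which the set first has size at most $N/2$ divides the pigeons into $a$
excluded earlier, $b$ excluded at this step, and $c$ remaining. At most
$a!\,b!\,c!$ of the $N!$ matchings take a given such step, a count
familiar from monotone circuits for the permanent \cite{JerrumSnir82}.
It gives the theorem unless $b$ is usually well above $N/2$. Exchanging
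the unmatched pigeon with the occupant of a hole shows that
$\E[b-a]\le2$, which excludes this (Appendix~\ref{app:lower}).

\section{Open problems}
\label{sec:open}

The optimal base for $\PHP_n$ in general resolution is now bounded away
from both $1$ and $2$, and we do not know its value. Our Tseitin
examples have large degree, so the corresponding questions for cubic
graphs and for square grids are not settled here. Finally, Beck and
Impagliazzo \cite{BeckImpagliazzo13} constructed $k$-CNF formulas on
$n$ variables that need regular refutations of size
$2^{(1-\varepsilon_k)n}$, with $\varepsilon_k\to0$. Our results show
that a sharp base for regular resolution need not carry over to general
resolution. They do not decide whether some other $k$-CNF formulas are
that hard for general resolution.

\clearpage
\appendix

\section{Records, restarts, and persistence}
\label{app:game}

We prove the three lemmas of Section~\ref{sec:model}. The first proof
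makes explicit that a strategy may use unlimited private memory, which
the balancing rule in Appendix~\ref{app:upper} needs.

\begin{proof}[Proof of Lemma~\ref{lem:game}]
The plays of the strategy form a finitely branching tree with no
infinite branch, so the tree is finite. The height of a position is the
length of its longest continuation. Define the rank of a record as the
least height of a position at which it occurs. In order of increasing
rank, we attach to each record $\rho$ a derived clause that $\rho$
falsifies, creating at most one new node.

Choose a position of least height with record $\rho$. If the Prover has
won there, attach a falsified axiom. If the move is a deletion, the new
record has smaller rank, and its clause is also falsified by $\rho$. If
the move queries an unassigned variable $x$, both extensions of $\rho$
have smaller rank. Either one of their two clauses omits $x$ and is
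falsified by $\rho$, or the two clauses contain opposite literals on
$x$ and their resolvent is falsified by $\rho$.

The empty record receives the empty clause. The nodes below that clause
form a refutation of size at most $|\mathcal R|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:restart}]
Start from the state $(*,\ldots,*)$. After a round that does not win,
delete all entries outside $\rho(s')$ and play the round for $s'$. The
integer $\sum_{k:s_k\ne*}2^{m-k}$ strictly increases when $s$ is
replaced by a successor. Hence there are at most $2^m$ rounds, and
Lemma~\ref{lem:game} applies.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:persist}]
The total assignment follows the given path to $v$ and continues to
$A$. A variable assigned by $\tau$ is resolved before $v$ on this path,
so it is not resolved at $v$ or after it. Its literal in $A$ is
therefore inherited by every clause from $A$ up to $C_v$.
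\end{proof}

\section{Bounds for Tseitin formulas}
\label{app:tseitin}

The upper bound of Theorem~\ref{thm:tseitin} is derived from a
statement about arbitrary graphs. The lower bound and the numerical
estimates follow it. For disjoint vertex sets, $E(X,Y)$ is the set of
edges between them and $e(X,Y)$ is its size. We put
$\partial X=E(X,V\setminus X)$ and $\chi(X)=\sum_{v\in X}\chi(v)$. Sums
of edge values and charges are taken in $\mathbb F_2$.

\subsection{A refutation from a partition into four parts}

\begin{proposition}
\label{prop:four}
Let $G$ have $n$ vertices, $M$ edges, and maximum degree $d$. Partition
$V$ into parts $A_1,A_2,B_1,B_2$, and put $A=A_1\cup A_2$ and
$B=B_1\cup B_2$. Let $w$ be the largest value of $|\partial X|$ over
sets $X$ contained in a single part, and put
\[
 q=\max\{e(A_1,A_2),e(B_1,B_2)\},\qquad
 K=\max\Bigl\{\frac{\log3}2\,e(A,B)+q,\ w\Bigr\}.
\]
Then $S(\Ts(G,\chi))=O\bigl((M+n)2^{K+d}\bigr)$.
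\end{proposition}

\begin{proof}
We define the states, describe a round, and count its records.

\emph{States.} The cut $E(A,B)$ consists of four \emph{classes}
$E(A_i,B_j)$. Pair up the edges within each class, leaving at most one
edge of the class unpaired. If class $\gamma$ has $m_\gamma$ pairs,
give its $t$th pair the \emph{key} $t/m_\gamma$. Number all pairs
$1,\ldots,m$ in order of nondecreasing key; thus $m\le e(A,B)/2$. The
record $\rho(s)$ gives both edges of pair $k$ the value $s_k$ whenever
$s_k\ne*$. The \emph{presumed sum} of pair $k$ is $1$ if $s_k=*$ and
$0$ otherwise.

\emph{Choosing a part.} From $\rho(s)$, the Prover queries the unpaired
edges. The presumed sum of a class is the total of the presumed sums of
its pairs and the value of its unpaired edge, if there is one. Let
$\pi$ be the total over all four classes. Since $\chi(A)+\chi(B)=1$,
one of these two charges differs from $\pi$. Suppose that
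$\chi(A)\ne\pi$; the other case is symmetric.

The Prover queries all edges of the \emph{inner cut} $E(A_1,A_2)$. Let
$\pi_i$ be the sum of their values and of the presumed sums of the two
classes incident with $A_i$. Then $\pi_1+\pi_2=\pi\ne\chi(A)$, so
$\pi_i\ne\chi(A_i)$ for some $i$. Put $U=A_i$.

\emph{Verification.} The Prover treats the pairs in the order
$k=m,\ldots,1$. If pair $k$ is not in $\partial U$, any values stored
for it are deleted. If it is in $\partial U$ and $s_k\ne*$, its values
are kept. If it is in $\partial U$ and $s_k=*$, both its edges are
queried. Equal answers end the round: the entries for earlier pairs are
intact, so the record contains $\rho(s')$ for a successor $s'$. Unequal
answers confirm the presumed sum and are kept.

\emph{Elimination.} Say that a record \emph{isolates} a set $X$ if it
assigns all of $\partial X$ and these values do not sum to $\chi(X)$.
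If verification is completed, the record isolates $U$. Fix an order on
$V$. From a record isolating $X$, the Prover deletes all entries outside
$\partial X$ and queries the edges at the first vertex $v$ of $X$. If
the equation at $v$ fails, an axiom is falsified. Otherwise adding that
equation shows that the record isolates $X\setminus\{v\}$. No record
isolates the empty set, so the Prover wins.

\emph{The count.} Before verification, a record is determined by $s$
and at most $q+4$ answers. This gives $O(3^m2^q)=O(2^K)$ records.

Next fix $U$ and a pair $k$ with key $z$, and let $q_U\le q$ be the
size of the inner cut incident with $U$. While pair $k$ is treated, the
record is determined by $s_1,\ldots,s_k$, the values on the inner cut,
the values on later pairs in $\partial U$, and $O(1)$ further bits. The
first $k$ pairs have keys at most $z$, so $k\le zm$. The later pairs
have keys at least $z$, so at most $(1-z)m_\gamma+1$ of them lie in
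class $\gamma$. The two classes in $\partial U$ have $|\partial U|-q_U$
edges in total. Up to an additive constant, the logarithm of the number
of these records is therefore at most
\[
 zm\log3+q_U+(1-z)(|\partial U|-q_U)
 =z(m\log3+q_U)+(1-z)|\partial U|\le K.
\]
There are $O(M)$ choices of $U$ and $k$.

During elimination, $X$ is a nonempty final segment of one of the four
parts, which leaves at most $n$ choices. Each contributes $O(2^{w+d})$
records. Lemma~\ref{lem:restart} completes the proof.
\end{proof}

\subsection{The regular lower bound}

Following the odd component is Tseitin's method \cite{Tseitin68}, also
used in \cite{ItsyksonEtAl21,deColnetMengel23}; random Adversaries for
regular resolution appear in
\cite{BeameBeckImpagliazzo12,BeckImpagliazzo13}. We give a version that
keeps track of the constant. It uses the fact that the parity equations
of a graph are solvable exactly when every component has even total
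charge \cite[Lemma~4.1]{Urquhart87}.

\begin{proposition}
\label{prop:tseitin-regular}
Let $G$ be connected, with $n\ge2$ vertices. Suppose that every
partition of $V$ into three possibly empty sets of size at most $n/2$
has at least $W$ edges between different sets. Then
$\Sreg(\Ts(G,\chi))\ge2^{W-n}$.
\end{proposition}

\begin{proof}
We choose a random path from the root of a regular refutation. Consider
the graph of edges not yet queried, where the answers so far are added
to the charges of their endpoints. We maintain that exactly one
component $D$ has odd charge; initially $D=V$.

If the queried edge is not a bridge of this graph, answer with a fresh
random bit. This changes neither the components nor their charges. If
it is a bridge of an even component, give the answer that makes both
new components even. If it is a bridge of $D$, give the answer that
makes the larger new component odd, breaking ties arbitrarily. Each
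bridge query increases the number of components, so there are at most
$n-1$ of them.

At a leaf, $D$ is a single vertex. We can therefore stop at the first
node $v$ whose query would reduce $|D|$ to at most $n/2$. This query is
a bridge $e$ splitting $D$ into $D'$ and $D''$. The sets $D'$, $D''$,
and $V\setminus D$ all have size at most $n/2$. Every edge between two
of them, except $e$, has been queried and has an endpoint in $D$.

For each $u\in D$, reversing the charge of $u$ makes all components
even. Hence the history has a total extension that violates only the
equation at $u$. That extension leads to an axiom mentioning every edge
at $u$. By Lemma~\ref{lem:persist}, the clause $C_v$ mentions all
queried edges at $u$. It thus has width at least $W-1$.

Fix any clause $C$ of width at least $W-1$. Along the random path, let
$Y$ be zero once an answer has satisfied a literal of $C$. Until then
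let $Y=2^t$, where $t$ is the number of random answers given to
variables of $C$. A random answer to such a variable doubles $Y$ or
makes it zero, with equal probabilities, and no other answer increases
it. Thus $\E Y\le1$ when the path stops. If it stops at a node carrying
$C$, the history falsifies $C$, and so $Y\ge2^{(W-1)-(n-1)}$. Each node
is consequently the stopping node with probability at most $2^{n-W}$.
\end{proof}

\subsection{Expanders}

\begin{proof}[Proof of Theorem~\ref{thm:tseitin}]
For disjoint sets $X,Y$ of sizes $xn,yn$, the expander mixing lemma
\cite[Chapter~4]{Vadhan12} states that
\begin{equation}
 |e(X,Y)-2Mxy|\le2\eta M\sqrt{x(1-x)y(1-y)}\le\eta M/2.
 \label{eq:mixing}
\end{equation}
In particular, $|\partial X|\ge2(1-\eta)Mx(1-x)$. A partition into sets
of sizes $x_in$ with all $x_i\le1/2$ therefore has at least
\[
 (1-\eta)M\sum_ix_i(1-x_i)\ge(1-\eta)M/2
\]
crossing edges. A simple graph with an edge has an eigenvalue at most
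$-1$, so $\eta d\ge1$ and $n=2M/d\le2\eta M$.
Proposition~\ref{prop:tseitin-regular} now gives the lower bound.

For the upper bound we may assume $n\ge7$. Take
$|A_1|=|B_1|=\lfloor0.4n\rfloor$, and divide the other vertices as
evenly as possible between $A_2$ and $B_2$. These two parts have size
at most $0.1n+2\le0.4n$. By~\eqref{eq:mixing},
\[
 e(A,B)\le\frac{1+\eta}2M,\qquad
 q\le\Bigl(0.08+\frac\eta2\Bigr)M+d,\qquad
 w\le\Bigl(0.48+\frac\eta2\Bigr)M.
\]
Since $\frac12\log3<0.8$, Proposition~\ref{prop:four} applies with
$K\le(0.48+\eta)M+d$. The last assertion of the theorem follows from
$0.481<0.97\cdot0.4975$ and $d+\log n=o(M)$.
\end{proof}

\section{The pigeonhole refutation}
\label{app:upper}

Here we construct the refutation of Theorem~\ref{thm:upper}. Assigning
the last pigeon to the last hole restricts $\PHP_{n+1}$ to $\PHP_n$,
and restrictions do not increase refutation size. We may thus assume
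that $n=2m$ is even and large. Fix the parameters
\[
 \theta=\frac1{16},\qquad g=\lceil n^{1/4}\rceil,\qquad
 T=\Bigl\lfloor\frac m{16g}\Bigr\rfloor,\qquad
 r=g\sqrt m+2\Bigl\lceil\frac mg\Bigr\rceil+g.
\]
Both $T$ and $r$ are $O(n^{3/4})$. Whenever a set of variables is
queried, the queries are made in a fixed order.

\subsection{States, slots, and clashes}

Split the pigeons into sides $P_0$ and $P_1$ of sizes $m+1$ and $m$,
and the holes into pairs $J_1,\ldots,J_m$. For a set $Q$ of pigeons and
a set $W$ of holes, let $Z[Q,W]$ be the record setting $x_{ij}=0$ for
all $i\in Q$ and $j\in W$. If $W$ is a family of sets of holes, we mean
its union. Define
\[
 \rho(s)=\bigcup_{k:\,s_k\ne*}Z[P_{1-s_k},J_k].
\]
Thus $s_k=b$ records that only side $b$ can use the pair $J_k$. Write
$s_{\le k}$ for the state $(s_1,\ldots,s_k,*,\ldots,*)$.

The \emph{slots} of side $b$ are the following sets of holes. A pair
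with $s_k=b$ supplies its two holes as two singleton slots. A pair with
$s_k=*$ supplies the single slot $J_k$. A pair with $s_k=1-b$ supplies
none. Each pair supplies two slots to the two sides together, and there
are $2m+1$ pigeons. Hence some side has fewer slots than pigeons.

For the round starting at $\rho(s)$, let $b$ be the first such side and
put $P=P_b$. From now on, slots are those of this side. There are at
most $|P|-1\le m$ of them, and $\rho(s)$ sets $x_{ij}=0$ whenever
$i\in P$ and $j$ lies in no slot.

A \emph{clash} occurs at a pair $J_k=\{j,j'\}$ with $s_k=*$ if the
record contains $\rho(s_{\le k})$ and has $x_{ij}=x_{i'j'}=1$ for some
$i,i'\in P$, possibly equal. The Prover responds by querying the
variables of $Z[P_{1-b},J_k]$. An answer $1$ falsifies a hole axiom. If
all answers are $0$, the record contains $\rho(s')$ for the
successor~\eqref{eq:successor}. A clash therefore always ends the round
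in a way permitted by Lemma~\ref{lem:restart}.

\subsection{The three phases of a round}

In each phase the Prover passes through a sequence of \emph{base
records}. It deletes entries only when moving to a base record or
starting a new round.

\paragraph{Phase 1: removing pigeons.}
To \emph{place} a pigeon $i\in P$, the Prover queries the variables
$x_{ij}$ until one has value $1$. If none does, the pigeon axiom is
falsified. Otherwise the hole $j$ found lies in a slot $\sigma$, and the
Prover queries the variables of $Z[P\setminus\{i\},\sigma]$. An answer
$1$ in hole $j$ falsifies a hole axiom, and an answer $1$ in another
hole of $\sigma$ is a clash. If neither occurs, the record contains
$Z[P\setminus\{i\},\sigma]$, and we say that $i$ \emph{takes} $\sigma$.

For each side, fix in advance disjoint groups
$\Gamma_1,\ldots,\Gamma_T$ of $g$ pigeons each. The groups of $P$ are
treated in order, and each is \emph{accepted} or \emph{rejected}. After
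$t$ groups, let $X$ and $Y$ be the sets of slots taken by the accepted
and by the rejected groups. Let $Q$ be $P$ minus the accepted groups.
The base record is
\begin{equation}
 \rho(s)\ \cup\ Z[Q,X]\ \cup\
 Z\bigl[P\setminus(\Gamma_1\cup\cdots\cup\Gamma_t),\,Y\bigr].
 \label{eq:base1}
\end{equation}
For $t=0$ this is $\rho(s)$.

From~\eqref{eq:base1}, the Prover places the pigeons of $\Gamma_{t+1}$
one by one. The record excludes them from $X\cup Y$, and each placement
excludes the other pigeons from the slot just taken. If the round
continues, the group thus takes $g$ distinct new slots, from which all
of $P\setminus\Gamma_{t+1}$ is excluded. The record then contains the
next base record, whether the group is accepted or rejected.

The decision is made as follows. Divide $[m]$ into $g$ intervals of
length at most $\lceil m/g\rceil$. Let $u_t\in\mathbb R^g$ count the
slots taken by $\Gamma_t$ in the pairs of each interval. Put
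$\Delta_0=0$. Accept $\Gamma_t$ exactly when $\Delta_{t-1}\cdot u_t<0$,
and set
\[
 \Delta_t=\Delta_{t-1}+(\xi_t-\theta)u_t,
\]
where $\xi_t$ is $1$ on acceptance and $0$ on rejection. These vectors
belong to the Prover's private memory and are not part of the record.

Let $X$ and $Q$ now denote the sets at the end of the phase. Call a
slot \emph{free} if it is not in $X$. Let $\ell_k$ be the number of
slots in the first $k$ pairs, and let $X_k$ consist of those that are
in $X$.

\begin{lemma}[Balanced removal]
\label{lem:balance}
If Phase~1 is completed, then $|X_k|\le\theta\ell_k+r$ for every $k$.
The number of free slots is less than $|Q|$ and at most $\kappa n+r$.
\end{lemma}

\begin{proof}
The rule gives $(\xi_t-\theta)\,\Delta_{t-1}\cdot u_t\le0$, and
$\|u_t\|_2\le\|u_t\|_1=g$. Hence
$\|\Delta_t\|_2^2\le\|\Delta_{t-1}\|_2^2+g^2$, and so
\[
 \|\Delta_T\|_1\le\sqrt g\,\|\Delta_T\|_2
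 \le\sqrt{g\cdot Tg^2}\le g\sqrt m.
\]
All slots taken in the phase are distinct. In any union of intervals,
the number of slots of $X$ therefore differs by at most $g\sqrt m$ from
$\theta$ times the number of slots of $X\cup Y$. The first $k$ pairs
consist of whole intervals and at most $\lceil m/g\rceil$ further
pairs, each with at most two slots. This proves the first assertion.

Taking all intervals gives
$|X|\ge\theta gT-g\sqrt m\ge n/512-r$. There are at most $m$ slots, so
at most $\kappa n+r$ are free. Finally, $|Q|=|P|-|X|$, and there are
fewer than $|P|$ slots.
\end{proof}

\paragraph{Phase 2: verification.}
The Prover now replaces each free slot by a single hole, treating the
pairs in the order $k=m,\ldots,1$. Before pair $k$ is treated, the base
record is
\begin{equation}
 \rho(s_{\le k})\ \cup\ Z[Q,X_k]\ \cup\
 Z\bigl[Q,\,(J_{k+1}\cup\cdots\cup J_m)\setminus H\bigr],
 \label{eq:base2}
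\end{equation}
where $H$ consists of one hole from each free slot in the later pairs.
For $k=m$ and $H=\varnothing$, this is contained in the last base
record of Phase~1.

If $J_k$ is not itself a free slot, no query is needed. The holes that
form free singleton slots in $J_k$ are added to $H$. The record already
excludes $Q$ from every other hole of $J_k$, through $\rho(s_{\le k})$
or through $Z[Q,X_k]$.

If $J_k=\{j,j'\}$ is a free slot, the Prover queries $x_{ij}$ for
$i\in Q$ until an answer is $1$. If all are $0$, it adds $j'$ to $H$.
Otherwise it queries $x_{ij'}$ for $i\in Q$. An answer $1$ is now a
clash. If all these answers are $0$, it adds $j$ to $H$.

Unless the round has ended, the record contains~\eqref{eq:base2} with
$k-1$ in place of $k$, and the Prover deletes everything else. After
pair $1$, the record is $Z[Q,[n]\setminus H]$, and $|H|<|Q|$ by
Lemma~\ref{lem:balance}.

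\paragraph{Phase 3: elimination.}
The base records have the form
\begin{equation}
 Z[Q',[n]\setminus H'],\qquad |H'|<|Q'|,
 \label{eq:base3}
\end{equation}
starting from $Q'=Q$ and $H'=H$. Let $i$ be the least pigeon of $Q'$.
The Prover queries the variables $x_{ij}$ until one has value $1$, and
wins if none does. Otherwise it finds a hole $j\in H'$ and queries the
variables of $Z[Q'\setminus\{i\},\{j\}]$. An answer $1$ wins. If there
is none, it moves to the base record for $Q'\setminus\{i\}$ and
$H'\setminus\{j\}$. The Prover wins at the latest when $H'$ is empty.

\subsection{Counting the records}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Every round is finite and ends as Lemma~\ref{lem:restart} requires. We
count the descriptions of base records over all states and all plays,
and then the records between them. The numerical estimates we need are
\[
 \log3<1.585,\qquad h_2(\theta)<0.338,\qquad
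 y:=2^{h_2(\theta)}<1.265.
\]
The side $b$ and the set of accepted groups, which determine $Q$, have
at most $2^{T+1}$ values. The indices $t$ and $k$ have $O(n)$ values.
In each phase we first fix these data, at the cost of a factor
$2^{O(n^{3/4})}$.

\emph{Phase 1.} A record~\eqref{eq:base1} is then described by $s$,
$X\cup Y$, and $X$. There are $3^m$ states. Given $s$, the set
$X\cup Y$ consists of at most $m/16$ of at most $m$ slots.
By~\eqref{eq:subsets}, the number of descriptions is at most
\[
 3^m\,2^{h_2(\theta)m}\,2^{m/16}\le2^{1.986m}=2^{0.993n}
 \le2^{h_2(\kappa)n}.
\]

\emph{Phase 2.} A record~\eqref{eq:base2} is described by $s_{\le k}$,
$X_k$, and $H$. Given $s_{\le k}$, Lemma~\ref{lem:balance}
and~\eqref{eq:subsets} leave at most $15^ry^{\ell_k}$ choices for
$X_k$. The three values of a coordinate of $s$ contribute $0$, $1$, and
$2$ to $\ell_k$. The number of choices for $(s_{\le k},X_k)$ is thus at
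most
\begin{equation}
 15^r(1+y+y^2)^k\le15^r\,(3.87)^k.
 \label{eq:prefix}
\end{equation}
The set $H$ consists of at most $\kappa n+r$ of the $n-2k$ holes in
later pairs. Put $z=\kappa/(1-\kappa)=255/257$. The weights $z^{|H|}$
of all subsets of these holes sum to $(1+z)^{n-2k}$, and each possible
$H$ has weight at least $z^{\kappa n+r}$. Since
$z^{-\kappa}(1+z)=2^{h_2(\kappa)}$ and $(1+z)^2>3.96$, the number of
choices for $H$ is at most
\begin{equation}
 z^{-\kappa n-r}(1+z)^{n-2k}\le z^{-r}\,2^{h_2(\kappa)n}\,(3.96)^{-k}.
 \label{eq:suffix}
\end{equation}
The product of~\eqref{eq:prefix} and~\eqref{eq:suffix} is at most
$2^{h_2(\kappa)n+O(r)}$ for every $k$.

\emph{Phase 3.} In~\eqref{eq:base3}, the set $Q'$ is a final segment of
$Q$, and $|H'|\le\kappa n+r$. By~\eqref{eq:subsets}, there are at most
$n\,z^{-r}2^{h_2(\kappa)n}$ descriptions.

\emph{Intermediate records.} After a base record, the queries are
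determined by its description and by the answers received since. Until
the next base record or the end of the round, nothing is deleted, so
there are at most $n(n+1)$ answers. At most $g+2$ of them equal $1$: in
Phase~1 there is one for each placement, at most one that creates a
clash, and at most one that falsifies a hole axiom; in the other phases
there are at most three. Each description therefore accounts for at
most $(n^2+n+1)^{g+3}=2^{O(g\log n)}$ records.

The total is $2^{h_2(\kappa)n+O(n^{3/4})}$, and
Lemma~\ref{lem:restart} gives the first bound of the theorem. For the
second, the standard inequality $2^{h_2(1/2-\mu)}\le2e^{-2\mu^2}$ with
$\mu=2^{-9}$ gives $2^{h_2(\kappa)}\le2\exp(-2^{-17})<1.999985$.
\end{proof}

\section{Regular refutations of the pigeonhole principle}
\label{app:lower}

The proof of Theorem~\ref{thm:lower} has two steps. We first identify
the information that a node determines, and then show that a random
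path often crosses the middle in a balanced way.

Fix a regular refutation of $\PHP_n^+$ and put $N=n+1$. A
\emph{critical assignment} encodes a bijection from $n$ of the pigeons
to the holes; the remaining pigeon is \emph{missing}. There are $N!$
critical assignments, and each falsifies only the pigeon axiom of its
missing pigeon.

\subsection{The deficient set of a node}

Let $\rho$ be a partial assignment with a critical extension. Let
$D(\rho)$ be the set of pigeons missing in some critical extension. Let
$G(\rho)$ be the bipartite graph of those pairs $(i,j)$ for which
$\rho$ neither sets $x_{ij}=0$ nor sets $x_{i'j}=1$ for some $i'\ne i$.
A set of pigeons is \emph{deficient} if it has fewer neighbors than
elements. Write $H(\rho)$ for the neighborhood of $D(\rho)$ in
$G(\rho)$. The first lemma is a case of the Dulmage--Mendelsohn
decomposition \cite{DulmageMendelsohn58}.

\begin{lemma}
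\label{lem:dm}
The set $D(\rho)$ is deficient in $G(\rho)$ and is contained in every
deficient set. A critical extension $\alpha$ of $\rho$ with missing
pigeon $i_0$ maps $D(\rho)\setminus\{i_0\}$ onto $H(\rho)$.
\end{lemma}

\begin{proof}
Every critical extension is a matching in $G(\rho)$, so its missing
pigeon lies in every deficient set. This proves the containment.

Given $\alpha$, draw an arc from $i$ to a different matched pigeon $i'$
when $(i,\alpha(i'))\in G(\rho)$. Let $R$ be the set of pigeons
reachable from $i_0$. Every hole is occupied, so the neighborhood of
$R$ is exactly $\alpha(R\setminus\{i_0\})$. Thus $R$ is deficient and
contains $D(\rho)$.

Conversely, take a simple path $i_0,i_1,\ldots,i_t$. For $1\le l\le t$,
put $i_{l-1}$ into the hole $\alpha(i_l)$ in place of $i_l$. By the
definition of $G(\rho)$, no variable raised to $1$ is set to $0$ by
$\rho$, and no variable lowered to $0$ is set to $1$ by $\rho$. We
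obtain a critical extension missing $i_t$. Hence $R=D(\rho)$.
\end{proof}

For a node $v$, let $\rho_v$ be the least partial assignment that
falsifies $C_v$. If $v$ lies on the path of a critical assignment, put
$D_v=D(\rho_v)$ and $H_v=H(\rho_v)$. The next lemma uses the
observation that a regular refutation cannot forget answers about a
pigeon whose axiom it still needs; compare \cite{RWY02,PitassiRaz04}.

\begin{lemma}
\label{lem:determined}
If a path to $v$ has a history $\tau$ with a critical extension, then
$D(\tau)=D_v$ and $H(\tau)=H_v$.
\end{lemma}

\begin{proof}
Since $\rho_v\subseteq\tau$, we have $D(\tau)\subseteq D_v$ and
$G(\tau)\subseteq G(\rho_v)$. We show that each $i\in D(\tau)$ has the
same neighbors in both graphs. Let $\alpha$ be a critical extension of
$\tau$ missing $i$, and suppose that $(i,j)\notin G(\tau)$.

If $\tau$ sets $x_{ij}=0$, then so does $\rho_v$, by
Lemma~\ref{lem:persist} applied to $\alpha$. Otherwise $x_{ij}$ is
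unassigned in $\tau$, and $\tau$ sets $x_{i'j}=1$ for some $i'\ne i$.
Change $x_{ij}$ to $1$ in $\alpha$. The result extends $\tau$, and the
only axiom of $\PHP_n^+$ that it falsifies is
$\neg x_{ij}\vee\neg x_{i'j}$. By Lemma~\ref{lem:persist}, $\rho_v$
sets $x_{i'j}=1$. In both cases $(i,j)\notin G(\rho_v)$.

It follows that $D(\tau)$ is deficient in $G(\rho_v)$, so it contains
$D_v$ by Lemma~\ref{lem:dm}. The two sets are equal, and so are their
neighborhoods.
\end{proof}

\subsection{Crossing the middle}

Along the path of a critical assignment $\alpha$ the history grows, so
the sets $D_v$ shrink, by Lemma~\ref{lem:determined}. They start with
all $N$ pigeons and end with the missing pigeon alone. Let $u$ be the
last node with $|D_u|>N/2$, and let $u'$ be the next node. Call
$(u,u')$ the \emph{crossing} of $\alpha$, and put
\[
 a=N-|D_u|,\qquad b=|D_u\setminus D_{u'}|,\qquad c=|D_{u'}|.
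\]
Then $a+b+c=N$, $a<N/2$, and $c\le N/2$.

\begin{lemma}[Exchange bound]
\label{lem:exchange}
For a uniformly random critical assignment, $\E[b-a]\le2$.
\end{lemma}

\begin{proof}
Let $\alpha$ miss $i_0$, and let $i$ be the occupant of a hole $j$. Let
$\alpha^j$ be obtained by putting $i_0$ into $j$ and making $i$ the
missing pigeon. The map $(\alpha,j)\mapsto(\alpha^j,j)$ is an
involution, and the two assignments differ exactly in $x_{i_0j}$ and
$x_{ij}$.

Call $j$ \emph{early} for $\alpha$ if its path queries one of these two
variables at or before $u$. The \emph{type} of an early hole is the
answer to the first such query. Suppose that this query occurs at $v$.
The paths of $\alpha$ and $\alpha^j$ coincide up to $v$, and
$|D_v|>N/2$. Hence $j$ is also early for $\alpha^j$, with the opposite
type. The expected number of early holes is therefore twice the
expected number of early holes of type $1$.

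We now bound these two numbers for a fixed $\alpha$. Let $\tau'$ be its
history at $u'$. If $j\notin H_{u'}$, then $(i_0,j)\notin G(\tau')$,
because $i_0\in D(\tau')$ and $H(\tau')=H_{u'}$. Thus $\tau'$ assigns
$x_{i_0j}$ or $x_{ij}$, and $j$ is early. Since $|H_{u'}|=c-1$, at
least $n-(c-1)=a+b$ holes are early.

Each early hole of type $1$ corresponds to an answer $1$ for its
occupant. At most one of these answers is given at $u$. A pigeon that
received an answer $1$ before $u$ is not in $D_u$. Distinct holes have
distinct occupants, so at most $a+1$ holes have type $1$. Taking
expectations gives $\E[a+b]\le2\E[a+1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Call a crossing \emph{balanced} if $b-a\le2$, and let $p$ be the
probability that a random critical assignment has a balanced crossing.
The integer $b-a$ is always at least $-N/2$. Lemma~\ref{lem:exchange}
gives $2\ge3(1-p)-pN/2$, that is,
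\[
 p\ge\frac2{N+6}.
\]

For a balanced crossing, $2b\le a+b+2\le N+2$. All of $a,b,c$ are
therefore at most $K=\lfloor N/2\rfloor+1$. Moving a unit to the
largest of three numbers does not decrease the product of their
factorials. We raise the largest to $K$ in this way and then merge the
other two, which gives $a!\,b!\,c!\le K!\,(N-K)!$.

Fix an edge $(u,u')$ of the refutation that occurs as a balanced
crossing. It determines $D_u,D_{u'},H_u,H_{u'}$. By Lemma~\ref{lem:dm},
a critical assignment with this crossing misses a pigeon of $D_{u'}$
and maps the rest of $D_{u'}$ onto $H_{u'}$. It maps
$D_u\setminus D_{u'}$ onto $H_u\setminus H_{u'}$, and the other $a$
pigeons onto the other holes. There are at most $c!\,b!\,a!$ such
assignments, a fraction at most $1/\binom NK$ of all $N!$.

The refutation thus has at least $p\binom NK$ edges. Every node has at
most two children, so it has at least $\binom NK/(N+6)$ nodes.
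\end{proof}

\end{document}
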